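\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\rmax}{\widetilde{\max}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Lipschitz geometry of K\"ahler-Einstein currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

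\begin{abstract}
We prove that the metric completion of a K\"ahler-Einstein current on a compact K\"ahler space with klt singularities is determined up to bi-Lipschitz equivalence by the complex structure, and near a point by the analytic germ. In particular, the Ricci-flat metrics in any two K\"ahler classes of a singular Calabi-Yau variety are uniformly equivalent. Nothing is assumed about the singular set or the tangent cones. The proof rests on a Schauder estimate for the complex Hessian and a \L ojasiewicz inequality for volume ratios.
\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

Singular K\"ahler-Einstein metrics are constructed by pluripotential theory \cite{EGZ}, which says little about their geometry near the singular set. A basic problem is to decide how much of this geometry is determined by the underlying variety. Song \cite{S} proved that the metric completion of a Ricci-flat current on a projective Calabi-Yau variety with crepant singularities is homeomorphic to the variety. Following work of Sz\'ekelyhidi \cite{Sz} and Fu-Guo-Song \cite{FGS}, Guo-Song-Sturm \cite{GSS} extended this to all K\"ahler-Einstein currents on compact K\"ahler spaces with klt singularities. The homeomorphism is now known to be bi-H\"older with respect to a smooth background metric \cite{LTZ, GSS2, GSS}. This compares two K\"ahler-Einstein distances only up to a small power.

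Finer results require hypotheses on the singularity. The tangent cone is an algebraic invariant in the setting of \cite{DS2, LWX}, but it can have non-isolated singularities, and the convergence to it need not be polynomial. Hein-Sun \cite{HS} and Zhang \cite{Z} obtained polynomial asymptotics when the cone has a smooth link and the second step of the Donaldson-Sun degeneration is trivial. Chiu-Sz\'ekelyhidi \cite{CS} obtained asymptotics for the potential when the germ is isomorphic to its cone. See \cite{SZ} for the conjectural picture.

A Lipschitz comparison with the background metric already fails for $\mathbb{C}^2/\pm1$. The optimal statement is that the canonical metrics are Lipschitz with respect to one another. This is our first main result.

\begin{theorem}\label{main1}
Let $X$ be a compact K\"ahler Calabi-Yau space with klt singularities, and let $\omega$, $\omega'$ be the Ricci-flat currents in any two K\"ahler classes. Then the following hold.
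\begin{enumerate}
\item There exists $C>0$ such that $C^{-1}\omega\leq\omega'\leq C\omega$ on $X_{reg}$.
\item The homeomorphisms with $X$ identify the metric completions of $(X_{reg},\omega)$ and $(X_{reg},\omega')$ by a bi-Lipschitz map.
\item Near a point $x\in X$, the resulting bi-Lipschitz structure depends only on the analytic germ $(X,x)$.
\end{enumerate}
\end{theorem}

The theorem is a special case of a result for a larger class of metrics. Let $X$ be a compact normal K\"ahler space with klt singularities and $\Omega$ a smooth adapted volume measure. By a \emph{singular K\"ahler metric} we mean a current $\omega=\theta+\ddbar\phi$ which is a smooth K\"ahler metric on $X_{reg}$, where $\theta$ is a smooth K\"ahler form on $X$, and $\phi$ and $\omega^n/\Omega$ are bounded. We call $\omega$ \emph{admissible} if
\begin{equation}\label{adm}
\omega^n=e^{\Lambda\phi+G}\Omega,
\end{equation}
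where $\Lambda\geq0$ is a constant, $G$ is H\"older continuous on $(X,d_\theta)$, and $\ddbar G\leq C\theta$ on $X_{reg}$. K\"ahler-Einstein currents of any sign are admissible (see section 2.1).

\begin{theorem}\label{main2}
Let $\omega$ and $\omega'$ be admissible metrics on compact K\"ahler spaces $X$ and $X'$ with klt singularities. Let $\Psi$ be a biholomorphism from an open set $U\subset X$ onto an open set of $X'$. Then for each $U_0\subset\subset U$ there exists $C>0$ such that
$$C^{-1}\omega\leq\Psi^*\omega'\leq C\omega \quad\text{on } U_0\cap X_{reg}.$$
\end{theorem}

For isolated singularities no global hypothesis is needed.

\begin{corollary}\label{main3}
Any two K\"ahler-Einstein metrics with bounded potentials on a punctured neighborhood of an isolated klt singularity are uniformly equivalent near the singular point.
\end{corollary}

Example \ref{ex} shows that Corollary \ref{main3} is false for non-isolated singularities, so some global hypothesis is necessary in Theorem \ref{main2}.

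As in \cite{HS}, we join two metrics by a path of Monge-Amp\`ere equations. The main step is to bound $\ddbar u$ when $\Delta u$ is H\"older continuous (Theorem \ref{schauder}). On a Calabi-Yau cone this reflects the fact that subquadratic harmonic functions are pluriharmonic \cite{HS, Ch}. The difficulty is that an error is made at each scale, and these errors are a priori only square summable. Section 3 gives a monotonicity formula and a nonlinear decay estimate for the errors. Section 4 proves a \L ojasiewicz inequality, in the spirit of Colding-Minicozzi \cite{CM} but for cones with singular links. Its proof is a quantitative form of the volume minimization of Martelli-Sparks-Yau \cite{MSY}, and it uses ideas of Donaldson-Sun \cite{DS2} on the holomorphic spectrum. In section 5 we combine the two to show that the errors are summable.

\section{Preliminaries}

\subsection{Singular K\"ahler metrics}

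We assume $n=\dim X\geq2$ and rely on the following known results.

\begin{theorem}\label{known}
Let $\omega$ be a singular K\"ahler metric on $X$.
\begin{enumerate}
\item \cite[Theorem 1.2]{CCHSTT} If $\Ric(\omega)\geq-C(\omega+\theta)$ on $X_{reg}$, then $\omega\geq c\theta$ for some $c>0$.
\item \cite[Theorem 1.1, Corollary 1.1]{GSS} If $\Ric(\omega)\geq-\omega$ on $X_{reg}$, then the metric completion of $X_{reg}$ is a noncollapsed $\mathrm{RCD}(-1,2n)$ space, and the identity of $X_{reg}$ extends to a homeomorphism with $X$.
\item \cite{GPSS} The diameter is at most $C$, and balls of radius $r\leq1$ have volume at least $cr^q$. Here $C,c,q$ depend only on $X$, $\Omega$, bounds for $\theta$, and $\sup\omega^n/\Omega$.
\item \cite[Theorem 1.2]{GSS} If $-\log(\omega^n/\Omega)$ is quasi-plurisubharmonic, then $d_\omega\leq Cd_\theta^{\,c}$ for some $C,c>0$.
\end{enumerate}
\end{theorem}

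If $G$ is as in (\ref{adm}) and smooth on $X_{reg}$, then (\ref{adm}) has a bounded solution which is smooth on $X_{reg}$. When $\Lambda=0$ one must add a normalizing constant to $G$. The resulting current is unique \cite{EGZ, BBEGZ}.

On the spaces in (2) we use freely the standard RCD theory: Laplacian and volume comparison, the mean value and weak Harnack inequalities, Green's function bounds, cut-off functions with bounded Laplacian, and the Lipschitz estimate for functions with bounded Laplacian \cite{J}. The singular set has zero capacity \cite[section 3.2]{S}, \cite[section 2.2]{GSS}. Hence bounded subsolutions on $X_{reg}$ are weak subsolutions on $X$ and obey the maximum principle. By Bochner's formula, bounded functions with constant Laplacian have Hessian in $L^2_{loc}$. This justifies all integrations by parts across $X_{sing}$ below.

If $\Ric(\omega)=\lambda\omega$, then $\log(\omega^n/\Omega)+\lambda\phi$ is locally the sum of a smooth function and a pluriharmonic one, so it is smooth by normality. Thus $\omega$ is admissible if $\lambda\leq0$. If $\lambda>0$, then $\phi$ is Lipschitz for $d_\omega$ because $\Delta\phi$ is bounded by (1). So $\phi$ is H\"older by (4), and $\omega$ is again admissible. Part (4) is used only for $\lambda>0$ and in section 5.3.

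We also recall H\"ormander's estimate \cite{De}. Suppose that $U\cap X_{reg}$ carries a complete K\"ahler metric. This holds if $U$ is Stein, or is a relatively compact sublevel set of a K\"ahler potential. If $\ddbar\Phi+\Ric(\omega)\geq\Theta>0$ and $f$ is orthogonal to the holomorphic functions in $L^2(U,e^{-\Phi})$, then
\begin{equation}\label{hor}
\int_U|f|^2e^{-\Phi}\leq\int_U|\dbar f|^2_\Theta e^{-\Phi}.
\end{equation}

\subsection{Scales and cones}

We write $\Delta=g^{p\bar q}\partial_p\partial_{\bar q}$ and integrate against $(\omega/2\pi)^n$. For a base point $x$ we put
$$\rho=\tfrac12d(x,\cdot)^2,\qquad D(s)=\{\rho<s\},\qquad \nu(s)=s^{-n}\Vol\, D(s).$$
Then $|\partial\rho|^2=\rho$, and $\nu=1$ on $\mathbb{C}^n$.

\begin{definition}
Fix $\ell\in\mathbb{Z}^+$, $v_0>0$ and $\alpha\in(0,1]$. We call $(X,\omega,x)$ a normalized ball if $\Ric(\omega)\geq-\omega$, $\nu(1)\geq v_0$, and there is an open set $U\supset\overline{D(100)}$ with the following properties.
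\begin{enumerate}
\item $U\cap X_{reg}$ carries a complete K\"ahler metric, and $\omega=\ddbar\phi$ on $U$ with $\phi$ locally bounded.
\item $\ell K_X$ has a generator $\sigma$ on $U$, and $F=-\ell^{-1}\log|\sigma|_\omega^2$ has $C^\alpha(d_\omega)$ seminorm at most $1$ on $D(100)$.
\end{enumerate}
\end{definition}

Unless stated otherwise, constants depend only on $n,\ell,v_0,\alpha$. To work \emph{at scale $j$} means to multiply $\omega$, $\rho$ and all potentials by $4^j$, and to normalize $\sigma$ so that $F(x)=0$. Put $\kappa=\kappa_j=2^{-\alpha j}$. At scale $j$ we have $\Ric=-\ddbar F\geq-\kappa\omega$, and so on balls of fixed radius
\begin{equation}\label{ric}
\|F\|_{L^\infty}+\|\nabla F\|_{L^2}+\|\Ric\|_{L^1}\leq C\kappa .
\end{equation}

Let $V_j=\nu(4^{-j})-C_0\kappa_j$. By Bishop-Gromov we can fix $C_0$ so that $V_{j+1}-V_j$ dominates both $\kappa_j$ and the oscillation of $\nu$ on $[4^{-j-1},4^{-j}]$. We measure the deviation from a cone by
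$$a=a_j=\sum_{k\geq0}\frac{V_{k+1}-V_k}{(1+|k-j|)^2}.$$
Then
\begin{equation}\label{aprop}
\sum_ja_j\leq C,\qquad a_k\leq(1+|k-j|)^2a_j,\qquad a_j\geq\kappa_j,\qquad a_j\geq(1+j)^{-2}.
\end{equation}
At scale $j$ we also have $|\nu(s)-V_j|\leq Ca(1+|\log s|)^2$ for $s\leq 100\cdot 4^j$. The next lemma is the usual approximation of Cheeger-Colding \cite{CC}.

\begin{lemma}\label{b}
At scale $j$ there is a function $b=b_j$ on $D(4)$ with $\Delta b=n$, $|\nabla b|\leq C$ and
$$\|b-\rho\|_{W^{1,1}}+\|b-\rho\|^2_{W^{1,2}}+\big\||\partial b|^2-b\big\|_{L^1}+\|\nabla^2b-g\|^2_{L^2}\leq Ca.$$
\end{lemma}

\begin{proof}
The measure $n-\Delta\rho$ is at least $-C\kappa$. Its integral against $(16-\rho)_+$ is $(n+1)\int_0^{16}(\nu(s)-\nu(16))s^nds\leq Ca$. So its total variation on $D(8)$ is at most $Ca$. Let $\rho-b$ be the Green potential in $D(16)$ of its restriction to $D(8)$. The Green's function bounds give the $W^{1,1}$ estimate. Since $b$ is Lipschitz on $D(6)$, the next two estimates follow. For the last one, integrate $\Delta(|\partial b|^2-b)\geq c|\nabla^2b-g|^2-C\kappa$ against a cut-off function.
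\end{proof}

A \emph{cone sequence} is a sequence of normalized balls, viewed at scales $j$ for which $a_j\to0$. We suppress the index of the sequence and pass to subsequences freely. A cone sequence converges to a noncollapsed $\mathrm{RCD}(0,2n)$ metric cone $\cC$ with volume ratio $V_\infty=\lim V_j$ \cite{DG}.

A harmonic function on a ball about the vertex expands into homogeneous harmonic functions. Their degrees are discrete and have finite multiplicity. We use the following facts from \cite{AH}, all valid on smaller balls. Sequences bounded in $W^{1,2}$ subconverge in $L^2$. Bounded harmonic functions subconverge uniformly and in $W^{1,2}$. Every harmonic function on $\cC$ is such a limit.

\section{K\"ahler potentials on almost conical balls}

\subsection{Peak functions}

We first construct K\"ahler potentials close to $\rho$, by a variant of the method of \cite{DS1, LS} which does not use the regular set of the cone. Let $d^c=\sqrt{-1}(\dbar-\partial)$, and at scale $j$ set
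$$\Gamma_j=\inf_{v\in W^{1,2}}\|d^c(\phi-\rho)-dv\|_{L^2(D(1))}.$$

\begin{lemma}\label{gauge}
$\Gamma_j\leq C(2^{-j}\Gamma_0+\sqrt{a_j})$.
\end{lemma}

\begin{proof}
Clearly $\Gamma_{j+1}\leq C\Gamma_j$. By (\ref{aprop}) it suffices to find $\delta>0$ such that $\Gamma_{j+1}\leq\Gamma_j/2+\delta^{-1}\sqrt{a_j}$ whenever $a_j\leq\delta$, since only $C/\delta$ indices are excluded. If there is no such $\delta$, we obtain a cone sequence with $\sqrt a=o(\Gamma_j)$ and $\Gamma_{j+1}\geq\Gamma_j/2$.

Choose $\eta=(d^c(\phi-b)-dv)/\Gamma_j$ with $\|\eta\|_{L^2(D(1))}\leq2$. Since $d^c(\phi-b)$ is coclosed, we may take $v$ harmonic. Then $\eta$ is coclosed and Hodge harmonic, and $d\eta\to0$ in $L^2$. By Bochner's formula, $\eta$ is bounded and $\nabla\eta$ is bounded in $L^2$ on smaller balls.

The Laplacian of $w=\eta(\nabla b)$ is $\langle\nabla^2b,\nabla\eta\rangle+\Ric(\eta,\nabla b)$, which tends to $0$ in $L^1_{loc}$. So $w$ converges to a harmonic function $\sum w_\lambda$, which vanishes at the vertex because $|w|\leq C|\nabla b|$. Subtract from $\eta$ the differentials of harmonic approximations of $\sum w_\lambda/\lambda$. Then $w\to0$ in $L^2(D(1/2))$.

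For $\chi\in C_c^\infty(0,1/2)$ we get $\int\langle dw,\eta\rangle\chi(b)=-\int w^2\chi'(b)\to0$. On the other hand $\langle dw,\eta\rangle=|\eta|^2+\frac12\nabla b\cdot\nabla|\eta|^2+o(1)$ in $L^1$. Hence
$$\int|\eta|^2\big((n-1)\chi(\rho)+\rho\chi'(\rho)\big)\to0.$$
This means that $\lim\int_{D(s)}|\eta|^2=cs^{n-1}$ for $s<1/2$. As $\eta$ is bounded, $c=0$. This contradicts $\Gamma_{j+1}\geq\Gamma_j/2$.
\end{proof}

Let $K=1+\sup_{D(100)}|\phi|$, so that $\Gamma_0\leq CK$. After multiplying $\omega$ by $4^j$ with $2^j$ comparable to $K$, we have $\Gamma_0\leq C$. \emph{We assume this in the rest of sections 3 and 4.} Then $\Gamma_j\leq C\sqrt{a_j}$.

\begin{lemma}\label{peak}
For each $\tau>0$ there is $\delta>0$ with the following property. If $a_j\leq\delta$, then there is a holomorphic function $f$ on $U$ such that, at scale $j$,
$$\int_U|f|^2e^{-\phi}\leq C,\qquad \sup_{D(4)}\big||f|^2e^{-\phi}-e^{-\rho}\big|\leq\tau,$$
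with $C$ independent of $\tau$. In particular, $\phi-\log|f|^2$ is a K\"ahler potential on $D(4)$ within $C\tau$ of $\rho$.
\end{lemma}

\begin{proof}
Along a cone sequence, Lemma \ref{gauge} gives $v$ with $\dbar(\phi-\rho+\sqrt{-1}v)\to0$ in $L^2(D(R))$, for any fixed $R$. Multiply $e^{(\phi-\rho+\sqrt{-1}v)/2}$ by a cut-off function of $\rho/R$, correct it by (\ref{hor}) with $\Phi=\phi$, and let $R\to\infty$ slowly. We obtain $f$ with $|f|e^{-\phi/2}-e^{-\rho/2}\to0$ in $L^2(U)$.

For the Chern connection of $e^{-\phi}$ we have $\Delta|f|^2=|\nabla f|^2-n|f|^2$ and $\Delta|\nabla f|^2\geq-C|\nabla f|^2$. Both norms are locally bounded, since $f$ and $\phi$ are locally Lipschitz. By the mean value inequality $|f|e^{-\phi/2}$ is uniformly Lipschitz on $D(5)$, so the convergence is uniform.
\end{proof}

\subsection{$L^2$-estimates}

We work at scale $j$. Let $\varphi$ be a K\"ahler potential on $D(2)$, and put
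$$\beta=b-\varphi,\qquad Y=\sup_{D(2)}|\beta|,\qquad \epsilon=(Y^2+a)^{1/2}.$$
We assume that $\epsilon$ is small, so that $\varphi$ is uniformly close to $\rho$. Let $\xi=\nabla^{1,0}\varphi$, so that $\xi f=\varphi_{\bar p}f_p$ in a unitary frame. Define
$$\psi=\varphi-|\partial\varphi|^2,\qquad\tilde\beta=2\mathrm{Re}\,\xi\beta-\beta.$$
The function $\beta$ is harmonic, and $\psi-\tilde\beta=b-|\partial b|^2+|\partial\beta|^2$. Hence on $D(3/2)$,
\begin{equation}\label{basic}
\|\tilde\beta\|_{L^\infty}+\|\nabla\tilde\beta\|_{L^2}\leq CY,\qquad\|\varphi_{pq}\|_{L^2}\leq C\epsilon,\qquad\|\psi-\tilde\beta\|_{L^1}\leq C\epsilon^2 .
\end{equation}
Since $\Delta\psi\leq C\kappa$, it follows that $\psi\geq-C(Y+a)$ on $\{\varphi<1\}$.

Fix $m=2n+2$. For $s\in[1/4,1]$, put $\chi=(s-\varphi)_+$ and
$$\langle f,h\rangle=\int f\bar h\,\chi^m,\qquad\cD(f,h)=\frac1{m+1}\int\langle\dbar f,\dbar h\rangle\chi^{m+1}.$$
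For harmonic $f$, integration by parts gives $\cD(f,h)=\langle\bar\xi f,h\rangle$. Let $\Pi$ be the orthogonal projection onto the holomorphic functions on $\{\varphi<s\}$.

\begin{lemma}\label{sharp}
$\|f-\Pi f\|^2\leq(1+C\kappa)\cD(f,f)$.
\end{lemma}

\begin{proof}
We use the trick of \cite{BC}. Work on $\{\varphi<s'\}$ with $s'<s$. Subtract a holomorphic function from $f$ to obtain $u$ orthogonal to the holomorphic functions for the weight $\chi^{m+1}$. Then $u/\chi$ is orthogonal to them for the weight $\chi^{m+2}$. With $\Theta=-\ddbar\log\chi=\omega/\chi+\sqrt{-1}\partial\varphi\wedge\dbar\varphi/\chi^2$, we have
$$|\dbar(u/\chi)|^2_\Theta\leq|\dbar f|^2/\chi+|u|^2/\chi^2.$$
So (\ref{hor}) gives $(m+2-C\kappa)\int|u|^2\chi^m\leq\int|\dbar f|^2\chi^{m+1}+\int|u|^2\chi^m$. Now let $s'\to s$.
\end{proof}

For a real function $u$ on $D(2)$, define
$$E(s)=E_u(s)=\min_h\int(u-h)^2\chi^m,\qquad\hat E(s)=s^{-(m+n+2)}E(s),$$
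where $h$ ranges over the pluriharmonic functions on $\{\varphi<s\}\cap X_{reg}$. By normality these are locally bounded on $\{\varphi<s\}$.

Suppose that $u$ is harmonic, and let $w=u-h$ be the minimizer. Then $w$ is harmonic and $\Pi w=0$. The mean value inequality on balls of radius $c\chi$ gives
\begin{equation}\label{wsup}
(|w|+|\nabla w|)\chi^m\leq C\sqrt E .
\end{equation}
If $E>0$, we put $\gamma=\gamma(s)=\cD(w,w)/E-1+C_1\kappa$. By Lemma \ref{sharp} we can fix $C_1$ so that $\gamma\geq\kappa$.

\begin{lemma}\label{mono}
If $u$ is harmonic, then $(\log\hat E)'\geq\gamma-C(Y+a)$ for almost every $s$ with $E(s)>0$.
\end{lemma}

\begin{proof}
Using $w$ as a competitor at levels $s'<s$, we get $E'\geq m\int w^2\chi^{m-1}$. Integrate $\Delta w^2=2|\dbar w|^2$ against $(s'-\varphi)_+^{m+1}$ and let $s'\to s$. This gives
$$2\cD(w,w)=m\int w^2|\partial\varphi|^2\chi^{m-1}-nE.$$
Since $|\partial\varphi|^2\leq s-\chi+C(Y+a)$, we conclude that
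$$(m+n+2+2\gamma-C\kappa)E\leq(s+C(Y+a))E'. \qedhere$$
\end{proof}

The function $E$ is nondecreasing, so this inequality can be integrated. The next lemma gives a definite gain when $u=\beta$.

\begin{lemma}\label{diss}
For $u=\beta$ we have $\sqrt E\leq C\epsilon^2+C\epsilon\gamma^{1/4}$.
\end{lemma}

\begin{proof}
Since $\sqrt E\leq CY$, we may assume $\gamma\leq1$. The form $(1+C\kappa)\cD(f,f)-\|f-\Pi f\|^2$ is nonnegative, and it is at most $C\gamma E$ at $w$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{cs}
|\cD(w,f)-\langle w,f\rangle|\leq C\big(\gamma E\,\cD(f,f)\big)^{1/2}
\end{equation}
for all $f$. We have $\langle w,\beta\rangle=E$ and $\langle w,\tilde\beta\rangle=2\mathrm{Re}\,\cD(w,\beta)-E$. Apply (\ref{cs}) to $\beta$ and to $\tilde\beta$, and then use (\ref{basic}) and (\ref{wsup}). This yields
\begin{equation}\label{d1}
E\leq|\cD(w,\psi)|+C\sqrt E\,(\sqrt\gamma\,Y+\epsilon^2).
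\end{equation}

Next, $\psi_q=-\varphi_{pq}\varphi_{\bar p}$, and $\nabla_{\bar p}\varphi_{pq}$ is a contraction of $\Ric$ with $\partial\varphi$. Therefore
\begin{equation}\label{d2}
|\cD(w,\psi)|\leq C\Big|\int w_{\bar p\bar q}\varphi_{pq}\chi^{m+2}\Big|+C\kappa\sqrt E\leq C\epsilon\sqrt H+C\kappa\sqrt E,
\end{equation}
where $H=\int|w_{pq}|^2\chi^k$ and $k=2m+4$. One integration by parts gives
$$H=k\int w_{\bar p\bar q}\varphi_pw_q\chi^{k-1}+O(\kappa E).$$
Applied first at levels $s'<s$, this shows that $H\leq CE$. Now $w_{\bar p\bar q}\varphi_p=\partial_{\bar q}(\bar\xi w-w)$, so a second integration by parts gives
$$H=k(k-1)\langle\bar\xi w-w,f\rangle+O(\kappa E),\qquad f=\chi^{m+2}\bar\xi w.$$
Here $\cD(f,f)\leq C(H+E)\leq CE$. Thus $H\leq C\sqrt\gamma\,E$ by (\ref{cs}). The lemma follows from (\ref{d1}) and (\ref{d2}).
\end{proof}

\subsection{Iteration}

Given a potential $\varphi_j$ at scale $j$, write $[u]_j=E_u(1)^{1/2}$, where $u$ is rescaled like a potential. Put $y_j=[\beta_j]_j$.

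\begin{proposition}\label{iter}
There is $\delta_0>0$ such that on each interval of indices where $a_j\leq\delta_0$, there are potentials $\varphi_j$ with $Y_j\leq C\sqrt{a_j}$ satisfying
\begin{enumerate}
\item $[u]_{j+1}\leq e^{C(Y_j+a_j)}[u]_j$ for every harmonic function $u$ on $D(2)$,
\item $Y_{j+1}\leq C(y_j+a_j)$,
\item $y_{j+1}+c\,y_{j+1}^5a_j^{-2}\leq y_j+Ca_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\varphi_j$ is given with $\epsilon_j$ small, and work at scale $j$. Let $\beta_j-h$ be the minimizer for $\beta_j$ at $s=1$, and define $\varphi_{j+1}=\varphi_j+h$ on $D(1/2)$. The harmonic function $b_{j+1}-b_j$ is $O(a_j)$ there by Lemma \ref{b}. This gives (2).

Since $|h|\leq CY_j$ on $D(1/2)$, we have $[u]_{j+1}^2\leq e^{CY_j}\hat E_u(s_1)$ with $s_1=1/4+CY_j$. So (1) follows from Lemma \ref{mono}.

Now take $u=\beta_j$ and put $y_*=\hat E(s_1)^{1/2}$. By Lemmas \ref{mono} and \ref{diss}, either $y_*\leq C\epsilon_j^2$, or $\gamma(s)\geq c(y_*/\epsilon_j)^4$ for almost all $s\in[s_1,1]$. In both cases $y_*+cy_*^5\epsilon_j^{-4}\leq y_j+C\epsilon_j^2$. Since $y_{j+1}\leq y_*+C\epsilon_j^2$ and $y_*\leq C\epsilon_j$, we obtain
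\begin{equation}\label{rec}
y_{j+1}+c\,y_{j+1}^5\epsilon_j^{-4}\leq y_j+C\epsilon_j^2 .
\end{equation}

It remains to arrange that $\epsilon_j\leq C\sqrt{a_j}$. Let $N=\max(y_j,y_{j-1})$. By (2), $\epsilon_j\leq C(N+\sqrt{a_j})$. If $\sqrt{a_j}\leq N$, then (\ref{rec}) gives $y_{j+1}\leq\vartheta N$ for a fixed $\vartheta<1$. Otherwise $y_{j+1}\leq C\sqrt{a_j}$. By (\ref{aprop}), an iteration started at $j_0$ with $\epsilon_{j_0}$ sufficiently small continues as long as $a_j$ is small, and it satisfies
$$\epsilon_j\leq C\vartheta^{(j-j_0)/2}\epsilon_{j_0}+C\sqrt{a_j}.$$
If $j_1$ is the first index of the interval, we start at $j_0=j_1-\lceil C|\log a_{j_1}|\rceil$. By (\ref{aprop}), $j_0\geq0$ and $a_j$ is small on $[j_0,j_1]$. Lemma \ref{peak} supplies $\varphi_{j_0}$.
\end{proof}

\section{A \L ojasiewicz inequality}

In this section we prove the following theorem.

\begin{theorem}\label{loj}
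There is a finite set $\cV\subset\mathbb{R}$ such that $\dist(V_j,\cV)\leq C\sqrt{a_j}$ for all normalized balls and all $j$.
\end{theorem}

We fix a cone sequence and write $V=V_j$. Until the end of the proof, estimates are meant on each fixed $D(R)$, and their constants may depend on $R$ and on the sequence. By Proposition \ref{iter}, there is a potential $\varphi$ on $D(R)$ with
\begin{equation}\label{pot}
\|\varphi-\rho\|_{W^{1,2}}+\|\psi\|_{L^2}+\|\varphi_{pq}\|_{L^2}\leq C\sqrt a .
\end{equation}
So by (\ref{hor}), a function whose $\dbar$ is small in $L^2$ is correspondingly close to a holomorphic function on a smaller ball.

For holomorphic $f$, put $\fo(f)=-\log\sup_{D(1)}|f|$. Suppose that $f$ and $h$ are uniformly bounded on each $D(R)$. The weak Harnack inequality for $C-\log|f|$ gives
\begin{equation}\label{small}
\begin{gathered}
\|\log|f|\|_{L^1(D(R))}\leq C(1+|\fo(f)|),\qquad\sup_{D(R)}\log|f|\leq C-c\,\fo(f),\\
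\fo(fh)\leq C(1+|\fo(f)|+|\fo(h)|).
\end{gathered}
\end{equation}

\subsection{Holomorphic functions on the cone}

Let $\cO_e$ be the space of homogeneous functions of degree $e$ on $\cC$ which are, on every ball, uniform limits of holomorphic functions. Let $\cO_{<e}$ be the sum of these spaces in degrees less than $e$.

\begin{lemma}\label{ring}
After passing to a subsequence, the following hold.
\begin{enumerate}
\item If $f$ is a limit of holomorphic functions on a ball about the vertex, then its homogeneous components lie in the spaces $\cO_e$.
\item Finitely many elements of $\bigcup_{e>0}\cO_e$ have the vertex as their only common zero.
\item $\dim\cO_{<e}\leq Ce^n$ for $e\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be harmonic on a ball in $\cC$, with harmonic approximations $f_i$. By (\ref{ric}) and (\ref{pot}), $\bar\xi f_i$ is bounded in $W^{1,2}$ and its Laplacian tends to $0$ in $L^1$. By a diagonal argument it converges to a harmonic function $Qf$, which does not depend on the approximation. For any compactly supported $\chi$,
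$$-\int Qf\,\bar h\,\chi'(\rho)=\lim\int\langle\dbar f_i,\dbar h_i\rangle\chi(\rho).$$
So $Q$ is symmetric on every sphere about the vertex. If $f$ and $h$ are homogeneous of different degrees, then $\int Qf\,\bar h$ and $\int f\,\overline{Qh}$ scale with different powers of the radius, and so both vanish. Thus $Q$ preserves degrees. Finally $Qf=0$ if and only if $\dbar f_i\to0$, and in that case the $f_i$ can be corrected to holomorphic functions.

(2) Let $y\in\cC$ with $\rho(y)=1$. Apply Lemma \ref{peak} with base points $y_i\to y$, potential $\varphi$ and $U=\{\varphi<10^3\}$. By (\ref{aprop}), it applies at some scale $k$ which is as large as we like and is bounded along the sequence. We obtain $f$ with $|f(y_i)|^2\geq\frac12e^{4^k\varphi(y_i)}$. The mean value inequality gives $|f(x)|^2\leq Ce^{4^k\varphi(x)}$. So the limit of $f$ separates $y$ from the vertex. Now use (1) and the compactness of the link.

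(3) Let $z$ be a holomorphic map approximating the functions in (2), scaled so that $|z|>3$ on $\partial D(1)$. Approximate $\cO_{<e}$ by a space of holomorphic functions of the same dimension. An element $f$ with $\sup_{D(4)}|f|=1$ has $\fo(f)\leq Ce$. By the weak Harnack inequality and the bound on $\nabla z$,
$$\int_{D(1)}\ddbar\log|f|\wedge(\ddbar|z|^2)^{n-1}\leq C\int_{D(1)}\Delta\log|f|\leq Ce.$$
Fix a regular point near $x$. By the monotonicity of Lelong numbers with respect to $z$, the order of vanishing of $f$ at this point is at most $Ce$. Counting jets proves (3).
\end{proof}

By (3), among monomials in any $n+1$ nonzero homogeneous elements, one can find more than $\dim\cO_e$ monomials of some common degree $e$. In particular, such elements satisfy a polynomial relation.

\subsection{Localization of the volume}

A \emph{frame} consists of holomorphic functions $z_1,\dots,z_N$ on balls of radii tending to infinity. They are required to converge to nonzero homogeneous functions, of degrees $d_k>0$, whose only common zero is the vertex. We suppose that we are given real numbers $\lambda_k\to d_k$ and $\epsilon\to0$, with $\epsilon\geq\sqrt a$, such that
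\begin{equation}\label{eig}
\|\xi z_k-\lambda_kz_k\|_{L^2}\leq C\epsilon.
\end{equation}
By (\ref{pot}), this does not depend on the choice of $\varphi$. For $\lambda=d$ it always holds with some $\epsilon\to0$.

Multiply $z_k$ by $e^{tc_k}$, where the $c_k>0$ are rationally independent and $t$ is large. Then $\max|z_k|\geq3$ on $\{\rho\geq1/4\}\subset\cC$. Moreover, no $n+1$ of the $z_k$ have modulus one at the same point of $\cC$, because one monomial dominates in the relation among them. So there is $\delta\in(0,1)$ such that, along the sequence, at most $n$ of the numbers $\log|z_k|^2$ lie in $[-\delta,\delta]$ at any point of $D(1)$. For $|I|=n$ put
$$W_I=\{y\in D(1):\ |\log|z_k|^2|<\delta\text{ for }k\in I,\ \log|z_k|^2<-\delta\text{ for }k\notin I\}.$$
The map $z_I=(z_k)_{k\in I}$ is proper from $W_I$ to a product of annuli. Its degree $m_I\geq0$ is bounded, so we may assume that it is constant along the sequence. Define the convex function
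$$M(\lambda)=\sum_Im_I\prod_{k\in I}\lambda_k^{-1}.$$
The next two lemmas are approximate forms of the Duistermaat-Heckman formula and of the vanishing of the Futaki invariant.

\begin{lemma}\label{dh}
$V=M(\lambda)+O(\epsilon)$. In particular, $V_\infty=M(d)$.
\end{lemma}

\begin{proof}
Put $t_k=\lambda_k^{-1}\log|z_k|^2$ and $\phi_1=\rmax(0,t_1,\dots,t_N)$. Here $\rmax$ is a regularized maximum \cite[I.5.18]{De} of fixed width much smaller than $\delta/\max d_k$. Then $\phi_1$ is a smooth plurisubharmonic function of $z$. Let $p_k=\partial\phi_1/\partial t_k$ and $h_1=\sum p_k$. Then $h_1=1$ on $\{\rho\geq1/4\}$. For $s\in[0,1]$, put
$$\phi_s=(1-s)\varphi+s\phi_1,\qquad h_s=(1-s)\varphi+sh_1,\qquad\omega_s=\ddbar\phi_s\leq C\omega.$$
Dots denote $s$-derivatives. Since $h_1=\sum\lambda_kz_k\,\partial\phi_1/\partial z_k$, (\ref{pot}) and (\ref{eig}) give, in $L^2$,
\begin{equation}\label{ham}
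\partial_{\bar q}h_s=\xi^p(\phi_s)_{p\bar q}+O(\epsilon),\qquad\dot h_s=\xi\dot\phi_s+O(\epsilon).
\end{equation}
Fix a nonzero $f\geq0$ in $C_c^\infty(0,1/2)$. Then $f(h_s)$ is supported in $D(1)$. Integration by parts gives
$$\frac{d}{ds}\int f(h_s)\omega_s^n=\int f'(h_s)(\dot h_s-\xi\dot\phi_s)\omega_s^n+O(\epsilon)=O(\epsilon).$$
At $s=0$ the integral is $(2\pi)^nV\int f(h)\,d(h^n)+O(\epsilon)$.

Now let $s=1$. Where $h_1<1$ and $\omega_1^n\neq0$, the entry $0$ and at least $n$ of the $t_k$ are close to the maximum. So such points lie in some $W_I$, where $\phi_1$ depends only on $z_I$. Passing to the coordinates $p_k$ and $\arg z_k$ for $k\in I$, we see that
\begin{equation}\label{toric}
\int g(p)\Big(\frac{\omega_1}{2\pi}\Big)^n=n!\sum_Im_I\prod_{k\in I}\lambda_k^{-1}\int_{\mathbb{R}_+^I}g(p)\,dp
\end{equation}
for any $g$ supported in $\{\sum p_k<1\}$. For $g=f(\sum p_k)$, this equals $M(\lambda)\int f\,d(h^n)$.
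\end{proof}

Since $V_\infty>0$, we may assume that $m_I>0$ for $I=\{1,\dots,n\}$. Then the image of $\cC$ under $z_I$ contains the unit torus. So $z_1,\dots,z_n$ are algebraically independent on $\cC$. The bounded holomorphic function
$$z_0=(dz_1\wedge\dots\wedge dz_n)^\ell/\sigma$$
has a nonzero limit, because $\int_{W_I}|dz_I|^2\geq c$.

Let $e_k=\xi z_k-\lambda_kz_k$. By (\ref{pot}), $\dbar e_k=O(\epsilon)$ in $L^2$. Integrating by parts against a cut-off, we get $\partial e_k=O(\epsilon)$ as well. Since $\nabla_\xi dz_k=(\lambda_k-1)dz_k+\partial e_k$, (\ref{ric}) shows that (\ref{eig}) also holds for $k=0$, with $\lambda_0=\ell(\lambda_1+\dots+\lambda_n-n)$. So the limit of $z_0$ is homogeneous of degree $d_0=\lim\lambda_0$.

For $\mu=(\mu_0,\dots,\mu_N)\in\mathbb{R}^{N+1}$, define
$$A(\mu)=\sum_{k=1}^n\mu_k-\frac{\mu_0}{\ell},\qquad Z=\sum_{k=1}^n\mu_kz_k\frac{\partial}{\partial z_k},\qquad T_k=z_0(Zz_k-\mu_kz_k).$$
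Note that $A(\lambda)=A(d)=n$. The vector field $Z$ is holomorphic where $z_0\neq0$, and $z_0Z$ is bounded. So $T_0,\dots,T_N$ are bounded holomorphic functions.

\begin{lemma}\label{futaki}
Fix $\mu$. If $\fo(T_k)\geq L$ for all $k$, where $L\to\infty$, then
$$\partial_\mu M(\lambda)=-A(\mu)V+O(\epsilon+1/L).$$
\end{lemma}

\begin{proof}
Let $u=\log|z_0|^2$. By (\ref{small}), $u$ is bounded in $L^1$. Fix a small $c>0$. Then $\Vol\{u<-cL/2\}\leq C/L$, and there is $t\in[cL,2cL]$ for which the shell $S=\{|u+t|<2\}$ has volume at most $C/L^2$. On $\{u>-t-2\}$, up to errors $O(e^{-cL})$, we have
$$Zz_k=\mu_kz_k,\qquad Zu=\mu_0,\qquad\mathrm{div}\,Z=A(\mu).$$
The divergence is taken with respect to the measure $e^{-F}\omega^n$, which is a constant multiple of $|z_0|^{-2/\ell}|dz_I|^2$.

Let $\eta$ be the product of a cut-off function of $u$, supported in this region, and a cut-off function of $|z_1|^2+\dots+|z_N|^2$ which equals $1$ on $D(1)$. Then $|Z\eta|\leq C$. We have $|Z|^2=Z(\bar Z\varphi)$ and $|\bar Z\varphi|\leq C|Z|$. So one integration by parts gives
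\begin{equation}\label{cln}
\int\eta^2|Z|^2\leq C\,\Vol(\mathrm{supp}\,\eta).
\end{equation}

Let $\zeta$ be a function of $u+t$ which increases from $0$ to $1$ on $[-1,1]$. The function $\rmax(u,-t)$ is subharmonic and bounded in $L^1$. Integrating its Laplacian against a cut-off gives $\|\nabla\zeta\|_{L^2}\leq C$. By (\ref{cln}), we get on $D(1)$
$$\|\zeta Z\|_{L^2}\leq C,\qquad\int|\nabla\zeta||Z|\leq C/L.$$

With the notation of the previous proof, consider
$$J(s)=\int\zeta\,(Z\phi_s)f(h_s)(\omega_s/2\pi)^n.$$
Differentiate in $s$, and integrate the term containing $\ddbar\dot\phi_s$ by parts. We use (\ref{ham}) and $\partial_{\bar q}(Z\phi_s)=Z^p(\phi_s)_{p\bar q}$. The terms containing $Z\dot\phi_s$ cancel, and so do those containing $f'$ up to $O(\epsilon)$. Therefore
$$|J'(s)|\leq C\epsilon\|\zeta Z\|_{L^2}+C\int|\nabla\zeta||Z|\leq C(\epsilon+1/L).$$

We now evaluate $J$ up to errors of this size. Let $f_1(h)=\int_h^\infty f$ and $B=\int f(h)h^ndh$. Since $|Z\zeta|\leq C$, we have
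$$J(0)=-\int\zeta Z(f_1(\varphi))=A(\mu)\int f_1(\varphi)=A(\mu)VB.$$
At $s=1$ we have $Z\phi_1=\sum p_k\mu_k/\lambda_k$. So (\ref{toric}) gives $J(1)=-\partial_\mu M(\lambda)B$.
\end{proof}

The hypothesis of Lemma \ref{futaki} comes from polynomial relations. Let $k\notin\{1,\dots,n\}$. Let $P(z_1,\dots,z_n,z_k)$ be a polynomial with bounded degree and coefficients, homogeneous for the weights $\mu$. Then
$$T_k\,\partial_kP(z)=z_0Z(P(z))-(\deg_\mu P)z_0P(z).$$
By the gradient estimate and (\ref{small}),
\begin{equation}\label{tang}
\fo(P(z))\leq C\big(1+|\fo(T_k)|+|\fo(\partial_kP(z))|\big).
\end{equation}

Let $\ft\subset\mathbb{R}^{N+1}$ be the space of weights for which any two monomials in $z_0,\dots,z_N$ that are not orthogonal on the link of $\cC$ have the same weight. It is a rational subspace containing $d$.

\begin{corollary}\label{lower}
We have $V\geq V_\infty-C\epsilon$. Moreover, the degrees $e$ with $\cO_e\neq0$, over all cone sequences, form a countable set $\Sigma$.
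\end{corollary}

\begin{proof}
Let $\mu\in\ft$. The $\mu$-homogeneous parts of a relation on $\cC$ are mutually orthogonal, so each is a relation. Take a nontrivial $\mu$-homogeneous relation $P(z_1,\dots,z_n,z_k)=0$ of least degree. It involves $z_k$, so $\partial_kP(z)\not\equiv0$ on $\cC$. Then $T_k\to0$ by (\ref{tang}), and Lemma \ref{futaki} gives in the limit
\begin{equation}\label{crit}
\partial_\mu M(d)=-A(\mu)M(d),\qquad\mu\in\ft .
\end{equation}

On holomorphic functions, $\xi$ is symmetric for the inner product of section 3.2. By (\ref{eig}), each monomial is an eigenfunction of $\xi$ up to $O(\epsilon)$. So the $\lambda$-weights of two monomials that are not orthogonal on $\cC$ differ by $O(\epsilon)$. Finitely many such pairs define $\ft$, and hence $\dist(\lambda,\ft)\leq C\epsilon$. Since $A(\lambda-d)=0$, convexity and (\ref{crit}) give
$$M(\lambda)\geq M(d)+\partial_{\lambda-d}M(d)\geq M(d)-C\epsilon.$$
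With Lemma \ref{dh}, this proves the first claim.

By (\ref{crit}), $d$ minimizes $M$ among the $\mu\in\ft$ with $A(\mu)=n$ and $\mu_1,\dots,\mu_N>0$. The function $1/(\mu_1\cdots\mu_n)$ is strictly convex in these $n$ variables. So any minimizer $\mu$ has $\mu_k=d_k$ for $1\leq k\leq n$, and defines the same vector field $Z$. Subtracting the corresponding $T_k$ gives $(\mu_k-d_k)z_0z_k\to0$, and so $\mu=d$. Thus $d$ is determined by $\ft$ and the integers $m_I$. Every positive degree occurs in some frame.
\end{proof}

\subsection{Proof of Theorem \ref{loj}}

It suffices to show that each $V_*\in\mathbb{R}$ has a neighborhood in which $|V_j-V_*|\leq C\sqrt{a_j}$, because the $V_j$ range in a compact interval. If this fails, there is a cone sequence with $|V-V_\infty|/\sqrt a\to\infty$. Choose integers $L\to\infty$ with
$$\sqrt a=o(1/L),\qquad 1/L=o(|V-V_\infty|),$$
and put $\epsilon=1/L$. We will prove that $|V-V_\infty|\leq C\epsilon$, which is a contradiction.

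By (\ref{aprop}), $j/L\to\infty$, and any choice of scales $j+t$ with $|t|\leq2L$ is again a cone sequence. Let $\|f\|_t$ be the $L^2$ mean of $f$ on $D(4^{-t})$. The argument has four steps.

\medskip
\noindent{\it Step 1: functions of prescribed growth.}
Fix $\gamma\notin\Sigma$. Call a holomorphic function \emph{$\gamma$-slow at $t$} if $\|f\|_{t+1}\geq2^{-\gamma}\|f\|_t$. On a limit cone, $\log\|f\|_t$ is convex in $t$, and it is never linear with the slope given by $\gamma$. So by compactness, far out in the sequence and for all $|t|\leq2L$, a function that is $\gamma$-slow at $t$ is $\gamma$-slow at $t+1$.

Let $n_t$ be the largest dimension of a space of functions that are $\gamma$-slow at $t$. Along any choice of $t$, both $n_t$ and $n_{t+1}$ converge to $\dim\cO_{<\gamma}$ of the corresponding limit cone. Indeed, a limit space of slow functions projects injectively to $\cO_{<\gamma}$, and conversely $\cO_{<\gamma}$ can be approximated. So $n_t$ is eventually independent of $t$. Consequently all these limit cones have the same degrees, with the same multiplicities.

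Given $e$, choose $\gamma_-<e<\gamma_+$ outside $\Sigma$ and close to $e$. Take a space of dimension $\dim\cO_{<\gamma_+}$ which is $\gamma_+$-slow at $-L$, and hence at all later $t$. Diagonalize $\|\cdot\|_L$ and $\|\cdot\|_{L+1}$ on it. We find a subspace $\cH_e$ of dimension $\dim\cO_e$ with no nonzero element that is $\gamma_-$-slow at $L$, and hence none at any earlier $t$. Letting $\gamma_\pm\to e$ slowly, we have
\begin{equation}\label{growth}
\|f\|_{t+1}=2^{-e+o(1)}\|f\|_t\qquad\text{for }f\in\cH_e,\ |t|\leq L .
\end{equation}
If $L-|t|\to\infty$, then $\cH_e$ converges at scale $j+t$ to the space $\cO_e$ of the limit cone.

\medskip
\noindent{\it Step 2: approximation by $\cH_e$.}
Choose $\delta>0$ such that no degree other than $e$ lies within $4\delta$ of $e$. Suppose that for $|t|\leq L-C$ we have $\|g\|_t\leq C2^{-et+\delta|t|}$, and that $g$ is within $\tau2^{-et+\delta|t|}$ of a holomorphic function in $\|\cdot\|_t$. We claim that
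\begin{equation}\label{shadow}
\dist_{L^2(D(R))}(g,\cH_e)\leq C(\tau+2^{-\delta L}).
\end{equation}

Let $r_t$ be $2^{et}$ times the distance from $g$ to $\cH_e$ in $\|\cdot\|_t$. Choose $t$ to maximize $r_t2^{-2\delta|t|}$. If the claim fails, this maximum is much larger than $\tau+2^{-\delta L}$. Since $r_t\leq C2^{\delta|t|}$, it follows that $L-|t|\to\infty$.

Subtract from $g$ its best approximation at $t$, and normalize the result $g'$ so that $\|g'\|_t=1$. Compare the best approximations at consecutive scales and use (\ref{growth}). This gives $\|g'\|_{t+k}\leq C2^{-ek+3\delta|k|}$. For each fixed $k$, the distance from $g'$ to the holomorphic functions in $\|\cdot\|_{t+k}$ tends to $0$. So $g'$ converges strongly, and by Lemma \ref{ring} and the growth bound its limit lies in $\cO_e$. But the limit has norm one and is orthogonal to $\cO_e$. This proves (\ref{shadow}).

\medskip
\noindent{\it Step 3: the frame.}
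Let $f\in\cH_e$ with $\|f\|_0=1$, and put $g=\nabla\rho\cdot\nabla f$. We have $\partial_{\bar q}(\xi f)=\varphi_{\bar p\bar q}f_p$ and $\sqrt{a_{j+t}}\leq(1+|t|)\epsilon$. So (\ref{pot}) at scale $j+t$ shows that Step 2 applies with $\tau=C\epsilon$. Thus $\xi f$ is within $O(\epsilon)$ of $\cH_e$.

The compression of $\xi$ to $\cH_e$ is Hermitian for the inner product of section 3.2. Take orthonormal eigenbases for finitely many $e>0$, as in Lemma \ref{ring} (2). We obtain a frame satisfying (\ref{eig}) with $\epsilon=1/L$. By Corollary \ref{lower}, $V\geq V_\infty-C\epsilon$.

\medskip
\noindent{\it Step 4: the upper bound.}
By (\ref{growth}) and the gradient estimate, each of $z_0,\dots,z_N$ is bounded by $C2^{-d_kt+o(1)|t|}$ on $D(4^{-t})$ for $|t|\leq L-C$. So Step 2 applies with $\tau=0$ to each fixed monomial.

Fix $k\notin\{1,\dots,n\}$. Choose more than $\dim\cO_e$ monomials in $z_1,\dots,z_n,z_k$ of the same weighted degree $e$. By (\ref{shadow}), there is a $d$-homogeneous polynomial $P$ of bounded degree, with coefficient vector of norm one, such that $\fo(P(z))\geq cL$. Among all subsequences, all $c>0$ and all such sequences $P$, choose one of least ordinary degree.

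The coefficient vector of $\partial_kP$ is bounded away from zero, since $z_1,\dots,z_n$ are algebraically independent on $\cC$. By minimality, $\fo(\partial_kP(z))=o(L)$. Then (\ref{tang}) gives $\fo(T_k)\geq c'L$ for $\mu=d$. By Lemmas \ref{futaki} and \ref{dh},
$$\partial_dM(\lambda)=-nV+O(\epsilon),\qquad\partial_\lambda M(\lambda)=-nM(\lambda)=-nV+O(\epsilon).$$
By convexity, $V_\infty=M(d)\geq M(\lambda)+\partial_{d-\lambda}M(\lambda)\geq V-C\epsilon$. \qed

\medskip
From now on, constants again depend only on $n,\ell,v_0,\alpha$.

\begin{corollary}\label{sum}
For each $p>1/2$ we have $\sum_ja_j^p\leq C_p$.
\end{corollary}

\begin{proof}
The indices with $\tau<\dist(V_j,\cV)\leq2\tau$ form at most $2|\cV|$ intervals, on each of which $V_j$ increases by at most $\tau$. Suppose that such an interval has length $T\geq6$. By averaging, some $j$ in its middle third has $a_j\leq C\tau/T+C/T^2$. Theorem \ref{loj} then gives $T\leq C/\tau$.

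So at most $C/\tau$ indices have $\dist(V_j,\cV)>\tau$. After removing $C/\tau$ of the increments $V_{k+1}-V_k$, the others have sum at most $C\tau$. Hence the $k$-th largest increment is at most $C/k^2$. For $1/2<p\leq1$ we conclude that
$$\sum_ja_j^p\leq\sum_k(V_{k+1}-V_k)^p\sum_{t\in\mathbb{Z}}(1+|t|)^{-2p}\leq C_p. \qedhere$$
\end{proof}

\section{Uniform equivalence of K\"ahler-Einstein currents}

\subsection{A Schauder estimate}

\begin{theorem}\label{schauder}
Let $(X,\omega,x)$ be a normalized ball with $x\in X_{reg}$, and let $K=1+\sup_{D(100)}|\phi|$. If $u$ is bounded on $D(100)$ and smooth on its regular part, then
$$|\ddbar u|_\omega(x)\leq CK^3\big(\|u\|_{L^\infty}+\|\Delta u\|_{C^\alpha}\big),$$
where the norms are taken on $D(100)$ and $C=C(n,\ell,v_0,\alpha)$.
\end{theorem}

\begin{proof}
Subtract $\Delta u(x)\phi/n$ from $u$, and rescale as in section 3.1. These two operations account for the factor $K^3$. So we may assume that $\Gamma_0\leq C$, $|u|\leq1$ and $|\Delta u|\leq d(x,\cdot)^\alpha$. At scale $j$, let
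$$U_j=\inf_h\sup_{D(2)}|u-h|,$$
where $h$ is pluriharmonic and $u$ is rescaled like a potential. Then $U_{j+1}\leq4U_j$. We will show that $U_j\leq C$. The theorem then follows by averaging $u-h$ over small circles about $x$ in complex lines.

Boundedly many indices have $a_j>\delta_0$. So it suffices to consider an interval on which Proposition \ref{iter} applies. Raise part (3) of that proposition to the power $2/3$. Since $y_{j+1}\leq C\sqrt{a_j}$, this gives
$$y_{j+1}^{2/3}+c\,y_{j+1}^{14/3}a_j^{-2}\leq y_j^{2/3}+Ca_j^{2/3}.$$
By Corollary \ref{sum}, $\sum y_{j+1}^{14/3}a_j^{-2}\leq C$. Now $y\leq y^{14/3}a^{-2}+a^{6/11}$ for all $y,a>0$, and $6/11>1/2$. Hence $\sum y_j\leq C$, and $\sum Y_j\leq C$ by part (2).

At scale $j$ we have $|\Delta u|\leq Ca_j$ on $D(4)$. So $u$ differs there from a harmonic function by $O(a_j)$. By part (1),
$$[u]_{j+1}\leq e^{C(Y_j+a_j)}[u]_j+Ca_j.$$
Finally, $[u]_j\leq CU_j$, and $U_{j+1}\leq C([u]_j+a_j)$ by the mean value inequality. Thus $U_j\leq C(1+U_{j_1})$ on the interval, where $j_1$ is its first index.
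\end{proof}

\subsection{The continuity path}

\begin{proposition}\label{global}
Any two admissible metrics $\omega_0$, $\omega_1$ on $X$ are uniformly equivalent.
\end{proposition}

\begin{proof}
Interpolate the data $\theta$, $\Lambda$, $G$ in (\ref{adm}) linearly in $s\in[0,1]$, and solve
$$\omega_s^n=(\theta_s+\ddbar\phi_s)^n=e^{\Lambda_s\phi_s+G_s+c_s}\Omega,\qquad\sup\phi_s=0.$$
The constants $c_s$ are bounded by Jensen's inequality, and so $|\phi_s|\leq C$ by \cite{EGZ}. We have $\Ric(\omega_s)\geq-C(\omega_s+\theta_0)$. So $w=\tr_{\omega_s}\theta_0$ is bounded for each $s$, by Theorem \ref{known} (1). The Chern-Lu inequality gives $\Delta_s(\log w-B\phi_s)\geq w-C$ for a large constant $B$. Hence $\omega_s\geq c\theta_0$ uniformly in $s$.

It follows that the Ricci curvature is uniformly bounded below, and that $\phi_s$ is uniformly Lipschitz for $d_{\omega_s}$. Cover $X$ by finitely many small Stein open sets. By Theorem \ref{known} (3), a fixed multiple of $\omega_s$ defines a normalized ball at every point, with uniform constants. On compact subsets of $X_{reg}$ the metrics $\omega_s$ are uniformly equivalent to $\theta_0$, and so they satisfy uniform higher order estimates.

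For $s<s'$, put
$$u=\frac{\phi_{s'}-\phi_s}{s'-s},\qquad f=\Lambda_su+\frac{c_{s'}-c_s}{s'-s}.$$
The concavity of $\log\det$ gives $\Delta_su\geq f-C$ and $\Delta_{s'}u\leq f+C$. Since $\Lambda_s\geq0$, the maximum principle gives $|f|\leq C$. By the weak Harnack inequality, both $\sup u-u$ and $u-\inf u$ are bounded in $L^1(\Omega)$. As $\inf u\leq0\leq\sup u$, we get $|u|\leq C$.

The difference quotients therefore subconverge smoothly on $X_{reg}$ as $s'-s\to0$. Any limit $\dot\omega=\theta_1-\theta_0+\ddbar\dot\phi$ has $|\dot\phi|+|\dot c|\leq C$ and satisfies
$$\tr_{\omega_s}\dot\omega=\Lambda_s\dot\phi+(\Lambda_1-\Lambda_0)\phi_s+G_1-G_0+\dot c.$$
In particular $\Delta_s\dot\phi$ is bounded, so $\dot\phi$ is Lipschitz. The right-hand side is then uniformly H\"older for $d_{\omega_s}$. Locally $\dot\omega$ has a bounded potential, and Theorem \ref{schauder} gives $|\dot\omega|_{\omega_s}\leq C$ on $X_{reg}$. Integrating in $s$ completes the proof.
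\end{proof}

This proves parts (1) and (2) of Theorem \ref{main1}.

\medskip
\noindent{\it Proof of Corollary \ref{main3}.}
By Artin's algebraization theorem and resolution of singularities, the germ lies on a projective variety $X$ whose only singular point is $x$. Let $z$ be a local embedding with $z(x)=0$. A K\"ahler form $\theta$ on $X$ has a potential $\tau$ on a small ball with $\tau(x)=0$ and $\tau\geq c|z|^2$.

Let $\varphi'$ be a bounded potential of a local K\"ahler-Einstein metric. Choose $B>\sup|\varphi'|+2$, and replace $\theta$ and $\tau$ by a large multiple. Then
\begin{equation}\label{glue}
\tilde\omega=\ddbar\,\rmax(\varphi',\tau-B)
\end{equation}
equals $\ddbar\varphi'$ near $x$ and equals $\theta$ near the boundary of the ball. It extends by $\theta$ to a singular K\"ahler metric on $X$, which is admissible by the argument of section 2.1. Now apply Proposition \ref{global} to the extensions of the two metrics. \qed

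\subsection{Dependence on the germ}

We now prove Theorem \ref{main2}, which contains Theorem \ref{main1} (3). When the singularities are not isolated, the metric (\ref{glue}) need not be admissible. We approximate it by admissible metrics using Berman's zero temperature limit \cite{Be}.

\medskip
\noindent{\it Proof of Theorem \ref{main2}.}
We identify $U$ with $\Psi(U)$ and work near a point $x\in U$. By Proposition \ref{global}, we may assume that $(\omega')^n$ is a smooth adapted measure. Its local potential $\varphi'$ is then Lipschitz for $d_{\omega'}$, and H\"older for $d_\theta$ by Theorem \ref{known} (4).

Define $\tilde\omega=\theta+\ddbar\tilde\phi$ on $X$ by (\ref{glue}). Then $\tilde\phi$ is H\"older and $\tilde\omega\geq c\theta$. On the gluing region $\tilde\omega\leq C\omega'$, and so $\tilde\omega^n\leq C\Omega$ on $X$. We scale $z$ and choose $\Omega$ so that $\tilde\omega=\omega'$ and $\Omega=(\omega')^n$ on $\{|z|<1\}$. For large real $k$, we solve
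$$\omega_k^n=(\tilde\omega+\ddbar u_k)^n=e^{ku_k}\Omega .$$
Each $\omega_k$ is admissible, with $\Lambda=k$ and $G=-k\tilde\phi$. We write $O(k^{-\infty})$ for a quantity that decays faster than any power of $k$.

\medskip
\noindent{\it Step 1: the potentials.}
Let $\theta+\ddbar\phi_0$ have volume form $c\Omega$. The constant $C/k$ is a supersolution, and $(\phi_0-\tilde\phi-C\log k)/k$ is a subsolution. So $|u_k|\leq Ck^{-1}\log k$ and $\omega_k^n\leq C\Omega$. On $\{|z|<1\}$, the function
$$\eta=Ck^{-1}(\log k)\exp\big(k^{1/3}(|z|^2-1)\big)$$
satisfies $|\ddbar\eta|_{\omega'}\leq Ck^{2/3}\eta$. So $\eta$ is a supersolution and $-\eta$ is a subsolution. Hence $u_k=O(k^{-\infty})$ on $\{|z|<3/4\}$.

The comparison principle also gives $|u_{k+h}-u_k|\leq C|h|$. By the concavity of $\log\det$, the function $\frac12(u_{k+h}+u_{k-h})-Ch^2$ is then a subsolution for the parameter $k$. So $u_k$ is uniformly semiconcave in $k$. Therefore any limit $\dot u$ of its difference quotients is bounded on $X$, and is $O(k^{-\infty})$ on $\{|z|<3/4\}$. It satisfies
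$$\Delta_k\dot u=k\dot u+u_k .$$

\medskip
\noindent{\it Step 2: polynomial bounds.}
We have $\Ric(\omega_k)\geq-k\omega_k-C\theta$. The Chern-Lu inequality for $\log\tr_{\omega_k}\theta-Bu_k$ gives $\theta\leq Ck\,\omega_k$, and so $\Ric(\omega_k)\geq-Ck\,\omega_k$. By the gradient estimate, $\tilde\phi+u_k$ and $\dot u$ are Lipschitz for $d_{\omega_k}$, with constants bounded by a power of $k$. The same bound holds for the H\"older norm of $\tilde\phi$. By interpolation, there is $\alpha>0$ such that $u_k$ and $\dot u$ are $O(k^{-\infty})$ in $C^\alpha(d_{\omega_k})$ on $\{|z|<1/2\}$.

\medskip
\noindent{\it Step 3: noncollapsing.}
On $\{|z|<1\}$ we have $\tr_{\omega'}\omega_k-n=\Delta'u_k\geq ku_k$. Testing against a cut-off function of $|z|^2$, we see that this function is $O(k^{-\infty})$ in $L^1(\{|z|<1/2\})$.

Let $r=1/k$ and $|z(y)|<1/4$, and put $f=d_{\omega_k}(y,\cdot)$. Then $|\nabla f|^2_{\omega'}\leq C\tr_{\omega'}\omega_k$. We apply the Poincar\'e inequality and the maximal function theorem on $(X',\omega')$. They give a set $S$ of volume $O(k^{-\infty})$ such that $|f(y')-f(y'')|\leq Cr$ whenever $y',y''\notin S$, $|z(y')|<1/3$ and $d_{\omega'}(y',y'')\leq r$.

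The ball $B_{\omega_k}(y,r)$ lies in $\{|z|<1/3\}$ by Step 2. It has volume at least $cr^q$ by Theorem \ref{known} (3), so it contains a point $y'\notin S$. Then $B_{\omega_k}(y,Cr)$ contains $B_{\omega'}(y',r)\setminus S$, and so has volume at least $cr^{2n}$.

\medskip
\noindent{\it Step 4: conclusion.}
By Steps 2 and 3, $k^2\omega_k$ defines a normalized ball at each such $y$, with uniform constants and $K\leq Ck^2$. Theorem \ref{schauder} gives $|\ddbar\dot u|_{\omega_k}=O(k^{-\infty})$ on the regular part of $\{|z|<1/4\}$. This is integrable in $k$. So for some $k_0$, we have $C^{-1}\omega_{k_0}\leq\omega_k\leq C\omega_{k_0}$ there for all $k\geq k_0$. Since $\omega_k\to\omega'$ weakly on this set, the same bounds hold for $\omega'$. Finally, $\omega_{k_0}$ is uniformly equivalent to $\omega$ by Proposition \ref{global}. \qed

\subsection{Sharpness and further questions}

The following example is of the type introduced by B\l ocki \cite{Bl}.

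\begin{example}\label{ex}
On $\mathbb{C}\times(\mathbb{C}^2/\pm1)$, consider
$$\varphi=\big((1+|z_1|^2)(|z_2|^2+|z_3|^2)\big)^{2/3}.$$
This is the potential of the Ricci-flat cone metric on the conifold, written in a chart of the small resolution. It is continuous, and it defines a smooth Ricci-flat metric on the regular part. But $\varphi_{1\bar1}\to0$ along the singular line, so this metric is not uniformly equivalent to the flat one.
\end{example}

The constants in our theorems come from compactness arguments and are not effective. We also do not prove that two K\"ahler-Einstein metrics become asymptotic at a singular point, modulo automorphisms of the tangent cone. It would be interesting to know whether this holds, and whether Theorem \ref{main2} extends to klt pairs.

\end{document}
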